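\documentclass[10pt,reqno]{amsart}
\usepackage{amsmath,amssymb}
\newcommand{\R}{\mathbb{R}}
\newcommand{\ve}{\varepsilon}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\dv}{\operatorname{div}}

\begin{document}

\title[Non-radial self-similar solutions]
{Non-radial self-similar blow-up profiles for the supercritical semilinear heat equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $N\ge3$. We study bounded positive solutions of
$$
-\Delta w+\frac12\,y\cdot\nabla w+\frac{w}{p-1}=w^p\quad\text{in }\R^N,
$$
which are the self-similar blow-up profiles of $u_t=\Delta u+u^p$. We show that if $p$ is
slightly larger than $(N+2)/(N-2)$, there are non-radial profiles with arbitrarily many
spikes accumulating to the maximum point of the Gaussian weight; while if $3\le d<N$ and $p$
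is slightly larger than $(d+2)/(d-2)$, there are non-radial profiles concentrating along
arbitrarily many spheres of dimension $N-d$. All of them decay like $|y|^{-2/(p-1)}$.
For $5\le d\le N$ the range of $p$ does not depend on the number of spikes. In particular,
a single exponent then carries infinitely many non-radial profiles, with unbounded energies.
\end{abstract}

\maketitle

\section{Introduction}

We are concerned with the problem
\begin{equation}\tag{1.1}
-\Delta w+\frac12\,y\cdot\nabla w+\frac{w}{p-1}=w^p,\qquad w>0\quad\text{in }\R^N,
\qquad w\in L^\infty(\R^N),
\end{equation}
where $N\ge3$ and $p>1$. We look for solutions that vanish at infinity and are not radially
symmetric. For any integer $d\ge3$ we write $p_d^*=(d+2)/(d-2)$.

Problem (1.1) comes from the semilinear heat equation $u_t=\Delta u+u^p$. A function $w$
solves (1.1) exactly when
\begin{equation}\tag{1.2}
u(y,t)=(T-t)^{-1/(p-1)}\,w\big(y/\sqrt{T-t}\,\big)
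\end{equation}
is a positive self-similar solution, bounded for each $t<T$, that blows up at time $T$.
Giga and Kohn \cite{GK} showed that bounded solutions of the equation in (1.1) describe the
rescaled limits of type I singularities. Their analysis rests on the energy
$$
E(w)=\int_{\R^N}\Big(\frac12|\nabla w|^2+\frac{w^2}{2(p-1)}-\frac{w^{p+1}}{p+1}\Big)
e^{-|y|^2/4}\,dy .
$$
They also proved that for $p\le p_N^*$ the only solution of (1.1) is a constant.

For $p>p_N^*$ much is known about radial solutions. We refer to \cite{T,L1,BQ} for infinitely
many of them when $p$ is below the Joseph--Lundgren exponent, to \cite{L2} for existence up to
the Lepin exponent $1+6/(N-10)$, to \cite{M1,M2} for nonexistence of nonconstant ones when $N$
and $p$ are large, to \cite{PQ} for the structure of the solution set, and to \cite{CRS} for
conditional stability; see also the book \cite{QS}. Without symmetry, Wang, Wei and Wu
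\cite{WWW} proved an energy gap between constant and nonconstant profiles. Non-radial
singularities were built in \cite{MRS}, where the limiting profile is a radial one extended
trivially in one more variable, and in \cite{DLMWZ}, where the blow-up is of type II along a
shrinking sphere. To our knowledge, every solution of (1.1) found so far is, after a rotation,
radial in some of the variables and independent of the others, and it has been open whether any
other solution exists. We answer this question in every dimension $N\ge3$.

Our starting point is the work of Y. Zhang \cite{Z} on planar Neumann problems of the form
$-\dv(a\nabla u)+au=a|x-q|^{2\alpha}u^p$ with large exponent. Two ideas from that work are
used here. The first is that a strict local maximum point of the coefficient $a$ can hold
arbitrarily many spikes in equilibrium; for exponential nonlinearities this goes back to Wei,
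Ye and Zhou \cite{WYZ}. The second is that rotational symmetry lowers the dimension at the
price of such a coefficient.

Both ideas apply to (1.1). Write $N=m+d$ with $m\ge0$ and $d\ge3$. If $m=0$, set
$x=(x_1,z)=y$. If $m\ge1$, write $y=(y',z)\in\R^{m+1}\times\R^{d-1}$ and set
$$
x=(x_1,z)=\big(|y'|-\sqrt{2m},\,z\big)\in\R^d .
$$
For functions of $x$ alone, the equation in (1.1) becomes
\begin{equation}\tag{1.3}
-\dv(a\nabla w)+\frac{a\,w}{p-1}=a\,w^p,\qquad
a(x)=(\sqrt{2m}+x_1)^m\,e^{-[(\sqrt{2m}+x_1)^2+|z|^2]/4}.
\end{equation}
The coefficient $a$ has a strict maximum at $x=0$. This point is the origin of $\R^N$ if $m=0$,
and it represents the sphere $\{|y'|=\sqrt{2m},\ z=0\}$ if $m\ge1$. The critical exponent of
(1.3) is $p_d^*$. To state the results, let
$$
\ve=d\Big(\frac12-\frac1{p+1}\Big)-1,\qquad
U(\zeta)=\Big(1+\frac{|\zeta|^2}{d(d-2)}\Big)^{-(d-2)/2},\quad\zeta\in\R^d .
$$
Thus $\ve\downarrow0$ as $p\downarrow p_d^*$, and $-\Delta U=U^{p_d^*}$.

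\medskip
\noindent{\bf Theorem 1.1.} {\it Let $N=d\ge3$. For any integer $k\ge2$ there is
$\bar p_k>p_d^*$ such that, for every $p\in(p_d^*,\bar p_k)$, problem {\rm(1.1)} has a
non-radial solution $w_{p,k}$ with $k$ spikes, which accumulate to the origin as
$p\downarrow p_d^*$. More precisely,
\begin{equation}\tag{1.4}
w_{p,k}=\delta^{-2/(p-1)}\Big[\sum_{j=0}^{k-1}U\Big(\frac{x-\xi_j}{\delta}\Big)+o(1)\Big],
\qquad \frac1C\le k\,\delta\,\ve^{-d/(2d-4)}\le C,
\end{equation}
where $o(1)\to0$ uniformly in $\R^N$, and the points $\xi_j$ are the vertices of a regular
$k$-gon with center $o(\sqrt\ve)$ and radius $(1+o(1))\sqrt{2d\ve}$. The set
$\{w_{p,k}>\frac12\max w_{p,k}\}$ has exactly $k$ components, and there is $C_{p,k}>0$ with
\begin{equation}\tag{1.5}
C_{p,k}^{-1}\le(1+|y|)^{2/(p-1)}\,w_{p,k}(y)\le C_{p,k}\qquad\text{in }\R^N .
\end{equation}
In particular, the solution {\rm(1.2)} blows up only at the origin.}

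\medskip
\noindent{\bf Theorem 1.2.} {\it Let $3\le d<N$ and $m=N-d$. For any integer $k\ge2$ there is
$\bar p_k>p_d^*$ such that, for every $p\in(p_d^*,\bar p_k)$, problem {\rm(1.1)} has a
non-radial solution $w_{p,k}$ concentrating along $k$ spheres of dimension $m$, which
accumulate to $\{|y'|=\sqrt{2m},\ z=0\}$ as $p\downarrow p_d^*$. More precisely, $w_{p,k}$
depends only on $x$, and the description in Theorem {\rm1.1}, from {\rm(1.4)} on, holds
unchanged.}

\medskip
\noindent{\bf Theorem 1.3.} {\it Let $5\le d\le N$. Then in Theorems {\rm1.1} and {\rm1.2}
the number $\bar p_k=\bar p$ can be taken independent of $k$, and {\rm(1.4)} is uniform in $k$.
In particular, for each fixed $p\in(p_d^*,\bar p)$, problem {\rm(1.1)} has infinitely many
non-radial solutions satisfying {\rm(1.5)}, no two of which differ by an orthogonal
transformation, and
$$
E(w_{p,k})\to\infty,\qquad \sup_{\R^N}|y|^{2/(p-1)}w_{p,k}\to\infty\qquad\text{as }k\to\infty .
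$$}

By (1.5), none of these solutions is constant along a direction, so none comes from a lower
dimension by trivial extension. They also exist where radial ones do not. Mizoguchi \cite{M1}
excluded nonconstant radial solutions for $N\ge12$ and $p>1+7/(N-11)$. In that range,
Theorem 1.2 with $d=3$ gives decaying profiles for $N\ge13$, and Theorem 1.3 with $d=5$ gives
infinitely many for $N\ge17$.

Our results are limited to exponents close to one of the numbers $p_d^*$. For $d=3,4$ we obtain
arbitrarily many profiles as $p\downarrow p_d^*$, but we do not prove that one exponent carries
infinitely many.

Let us compare the construction with earlier ones. As in \cite{Z}, the coefficient $a$ pushes
the spikes away from its maximum point and their mutual attraction holds them together. Here
each spike also has a free width, which is fixed by a balance between its neighbors and the
excess $p-p_d^*$. Slightly supercritical reductions go back to \cite{DFM}; see \cite{ACP} for
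reductions near higher critical exponents and \cite{PV} for clusters of critical bubbles.
Polygons with a large number of bubbles are due to Wei and Yan \cite{WY}. Instead of maximizing
a reduced energy, we locate the spikes by Pohozaev identities, as in \cite{PWY}. One of these
is a local version of the identity in \cite{GK}. They only require the solution up to a
relative error $o(1)$, and this is what allows estimates uniform in $k$ at a fixed exponent.

The proof is a Lyapunov--Schmidt reduction. Section 2 describes the approximate solution.
Section 3 solves the projected linear and nonlinear problems. Section 4 reduces (1.1) to three
scalar equations and expands them, and Section 5 proves the theorems. Facts about the linear
operator and the proofs of two lemmas are collected in the appendices.

\section{Approximating solutions}

Put
$$
\beta=\frac1{p-1},\qquad \vartheta=\frac12-\frac1{p+1}=\frac{1+\ve}d,\qquad
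q=p_d^*-1=\frac4{d-2},\qquad \cL=-\Delta+\frac12\,y\cdot\nabla+\beta .
$$
On functions of $x$ we have $\cL v=-a^{-1}\dv(a\nabla v)+\beta v$. The inverse $\cL^{-1}$ is
described in Appendix A. Balls $B_R=\{|x|<R\}$ and integrals refer to the variable $x\in\R^d$
unless stated otherwise. The function $a$ is smooth and positive on $\overline B_{4/3}$, where
\begin{equation}\tag{2.1}
\nabla\log a=-\big(\kappa x_1+O(x_1^2),\ z/2\big),\qquad
\kappa=\tfrac12\ \text{ if }m=0,\qquad\kappa=1\ \text{ if }m\ge1 .
\end{equation}
We call a function on $\R^N$ \emph{symmetric} if it depends only on $x$ and is invariant under
the rotation by $2\pi/k$ in the $(x_2,x_3)$-plane, under $x_3\mapsto-x_3$, and under $O(d-3)$
acting on $(x_4,\dots,x_d)$.

Let $\gamma=(d(d-2))^{(d-2)/2}$, so that $U\sim\gamma|\zeta|^{2-d}$ at infinity, and let
$$
A_1=\frac{(d-2)^2}2\,|\mathbb S^{d-1}|\,\gamma^2,\qquad A_2=\int_{\R^d}U^{p_d^*+1},\qquad
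\lambda_*=\frac{A_2}{A_1}.
$$
Our configuration space is the box
$\mathcal O=[\lambda_*/2,2\lambda_*]\times[-1,1]\times[1,2d]$.
For $(\lambda,\tau,r)\in\mathcal O$ we set
\begin{equation}\tag{2.2}
\begin{gathered}
\xi_j=\sqrt\ve\,\Big(\tau,\ r\cos\frac{2\pi j}k,\ r\sin\frac{2\pi j}k,\ 0\Big),\quad
0\le j<k,\qquad h=|\xi_1-\xi_0|,\\
\sigma_k=\sum_{j=1}^{k-1}\Big(\frac h{|\xi_j-\xi_0|}\Big)^{d-2},\qquad
H=\Big(\frac{\sigma_k}{\lambda\ve}\Big)^{1/(d-2)},\qquad \delta=\frac hH .
\end{gathered}
\end{equation}

\medskip
\noindent{\bf Convention.} Constants $C$, the relation $\asymp$, the terms $o(1)$ and all limits
as $\ve\to0$ are uniform on $\mathcal O$. \emph{If $d\ge5$ they are also uniform in $k\ge2$.}
If $d=3$ or $4$, the integer $k$ is fixed and they may depend on it. We always take $\ve>0$
small.

\medskip
Since $|\xi_j-\xi_0|\ge\frac2\pi h\min\{j,k-j\}$, we have $1\le\sigma_k\le C$. Hence
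\begin{equation}\tag{2.3}
|\xi_j|\le3d\sqrt\ve,\qquad kh\asymp\sqrt\ve,\qquad H\asymp\ve^{-1/(d-2)},\qquad
k\delta\asymp\sqrt\ve/H .
\end{equation}
Put $\cK=\delta^{-2}\cL^{-1}$. If $v\not\equiv0$ is bounded and
\begin{equation}\tag{2.4}
v=\cK[v_+^p],
\end{equation}
then $v>0$, and $w=\delta^{-2\beta}v$ is a classical solution of (1.1).

We measure functions with the weight $\Theta$ given by
$$
\ell_j=1+\frac{|x-\xi_j|}\delta,\qquad \ell=\min_j\ell_j,\qquad \omega=k\delta^{d-2},\qquad
\Theta=\sum_j\ell_j^{2-d}+\omega,
$$
through the norms $\|\phi\|=\sup|\phi|/\Theta$ and $\|F\|_*=\sup|F|/\Theta^{p_d^*}$. For any
function $f$ we write $\tilde f(\zeta)=f(\xi_0+\delta\zeta)$. Let $\alpha=5/2$ if $d=3$ and
$\alpha=7/2$ if $d\ge4$. The next two lemmas are proved in Appendix B.

\medskip
\noindent{\bf Lemma 2.1.} {\it
{\rm(i)} Fix $s\ge\alpha-2$. If $\ell_i(x)=\ell(x)$, then
$\sum_{j\ne i}\ell_j(x)^{-s}\le CH^{-s}$.

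{\rm(ii)} $\Theta=\ell^{2-d}+o(1)$ in $\R^N$, $\Theta\le C\ell_0^{2-d}$ in $B_{h/2}(\xi_0)$,
and $\Theta\le C\omega$ outside $B_{1/2}$.

{\rm(iii)} In $\overline B_{4/3}$ we have $\Theta\le C\sum_j\ell_j^{2-d}$,
$\Theta^q\le C\sum_j\ell_j^{-\alpha}$ and $\ell^2\Theta^q\le C$.

{\rm(iv)} $\delta^{-2}\omega^q=o(1)$, and $I:=\int_{B_1}\Theta^2=o(\ve)\,k\delta^{d-2}$.}

\medskip
\noindent{\bf Lemma 2.2.} {\it For symmetric $F$ we have $\|\cK F\|\le C\|F\|_*$. If, as
$\ve\to0$, the norms $\|F\|_*$ stay bounded and $\tilde F\to0$ locally uniformly in $\R^d$, then
$\|\cK F\|\to0$.}

\medskip
By (ii), $\Theta$ is bounded, so $\Theta^p\le C\Theta^{p_d^*}$. Let
$U_j=U((x-\xi_j)/\delta)\asymp\ell_j^{2-d}$. We define the approximate solution and its error by
$$
V=\cK\Big[\mathbf 1_{B_1}\sum_jU_j^{p_d^*}\Big],\qquad
R=V^p-\mathbf 1_{B_1}\sum_jU_j^{p_d^*}.
$$
Both are symmetric and vanish at infinity.

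\medskip
\noindent{\bf Proposition 2.3.} {\it We have $0<V\le C\Theta$ and $\|\cK R\|=o(1)$. Moreover,
\begin{equation}\tag{2.5}
\Big|V-\sum_jU_j\Big|\le C\ve^{1/4}\Theta\qquad\text{for }|x|\le6d\sqrt\ve .
\end{equation}}

\begin{proof}
The bounds on $V$ follow from Lemmas A.1 and 2.2. Let $\Gamma$ be the fundamental solution of
$-\Delta$ in $\R^d$, so that $U_j=\delta^{-2}\Gamma*U_j^{p_d^*}$. Since
$U_j^{p_d^*}\le C\ell_j^{-d-2}$, Lemma A.2 gives, for $|x|\le6d\sqrt\ve$,
$$
\big|\cK[\mathbf 1_{B_1}U_j^{p_d^*}]-U_j\big|
\le C\big(\delta^{d-2}+\delta^{1/2}\ell_j^{5/2-d}+\delta^d\big).
$$
The last term accounts for the part of $U_j^{p_d^*}$ outside $B_1$. In this region
$\delta\ell_j\le C\sqrt\ve$, so the right side is at most $C\ve^{1/4}\ell_j^{2-d}$. Summing over
$j$ proves (2.5). By (2.5) and Lemma 2.1(i), $\tilde V\to U$ and $\tilde R\to0$ locally
uniformly. As $\|R\|_*\le C$, Lemma 2.2 gives $\|\cK R\|=o(1)$.
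\end{proof}

\section{The linearized problem and the nonlinear problem}

Let
$$
Z_0=\zeta\cdot\nabla U+\frac{d-2}2U,\qquad Z_1=\partial_1U,\qquad Z_2=\partial_2U .
$$
We use the following nondegeneracy theorem \cite{R,BE}: every solution of
\begin{equation}\tag{3.1}
-\Delta\phi=p_d^*\,U^q\phi\qquad\text{in }\R^d
\end{equation}
with $\nabla\phi\in L^2$ and $\phi\in L^{2d/(d-2)}$ is a linear combination of
$Z_0,\partial_1U,\dots,\partial_dU$.

Fix a radial cut-off function $\chi\ge0$, equal to $1$ for $|\zeta|\le1$ and to $0$ for
$|\zeta|\ge2$. Then $\int\chi Z_lZ_{l'}=0$ for $l\ne l'$, and $b_l:=\int\chi Z_l^2>0$. For
$l=0,1,2$, let $\cZ_l$ be the symmetric function that equals $(\chi Z_l)((x-\xi_0)/\delta)$ in
$B_{2\delta}(\xi_0)$ and vanishes outside $\bigcup_jB_{2\delta}(\xi_j)$. For $c\in\R^3$ write
$c\cdot\cZ=\sum_lc_l\cZ_l$. Let $X$ be the Banach space of symmetric continuous functions
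vanishing at infinity, with the norm $\|\cdot\|$. On $X\times\R^3$ define
$$
\mathcal T(\phi,c)=\Big(\phi-\cK\big[pV^{p-1}\phi+c\cdot\cZ\big],\
\Big(\int_{\R^d}\chi Z_l\,\tilde\phi\,d\zeta\Big)_{l=0,1,2}\Big).
$$

\medskip
\noindent{\bf Proposition 3.1.} {\it The operator $\mathcal T$ is invertible and
$\|\mathcal T^{-1}\|\le C$.}

\begin{proof}
We first prove that $\|\phi\|+|c|\le C\|\mathcal T(\phi,c)\|$. If this fails, there is a sequence
with $\ve\to0$, $\|\phi\|+|c|=1$ and $\mathcal T(\phi,c)\to0$. Along it the point of
$\mathcal O$ may vary, and so may $k$ when $d\ge5$. We omit the index and argue in three steps.

{\bf Step 1:} Passing to the limit near a spike. Put $F=pV^{p-1}\phi+c\cdot\cZ$ and $u=\cK F$.
Then $\|F\|_*\le C$, $\|\phi-u\|\to0$, and
$$
-\Delta\tilde u-\delta\,(\nabla\log a)(\xi_0+\delta\zeta)\cdot\nabla\tilde u
+\beta\delta^2\tilde u=\tilde F .
$$
By elliptic estimates and Lemma 2.1(ii), along a subsequence $c\to c^\infty$ and
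$\tilde u,\tilde\phi\to\phi^\infty$ locally uniformly. The limit satisfies
$|\phi^\infty|\le(1+|\zeta|)^{2-d}$ and
\begin{equation}\tag{3.2}
-\Delta\phi^\infty=p_d^*U^q\phi^\infty+\sum_lc_l^\infty\chi Z_l,\qquad
\int\chi Z_l\phi^\infty=0,\quad l=0,1,2 .
\end{equation}
It is even in each of $\zeta_3,\dots,\zeta_d$. Interior estimates give
$|\nabla\phi^\infty|\le C(1+|\zeta|)^{1-d}$.

{\bf Step 2:} The limit vanishes. Test (3.2) against $Z_l$, which solves (3.1). The boundary
terms at infinity vanish by the decay just noted, so $b_lc_l^\infty=0$. Hence $\phi^\infty$
solves (3.1). By nondegeneracy and evenness it is a combination of $Z_0,Z_1,Z_2$, and the
orthogonality conditions in (3.2) give $\phi^\infty=0$.

{\bf Step 3:} Conclusion. Now $\tilde F\to0$ locally uniformly, so $\|u\|\to0$ by Lemma 2.2.
Thus $\|\phi\|+|c|\to0$, a contradiction. This proves the estimate. Since $V$ vanishes at
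infinity, Lemma A.1 shows that $\mathcal T$ is a compact perturbation of the identity.
The Fredholm alternative finishes the proof.
\end{proof}

We now solve the projected version of (2.4),
\begin{equation}\tag{3.3}
v=V+\phi=\cK\big[v_+^p+c\cdot\cZ\big],\qquad \int\chi Z_l\,\tilde\phi=0,\quad l=0,1,2 .
\end{equation}

\medskip
\noindent{\bf Proposition 3.2.} {\it Problem {\rm(3.3)} has a solution
$(\phi,c)\in X\times\R^3$ with $\|\phi\|+|c|=o(1)$. For fixed $p$ and $k$, both $c$ and
$v\in C^1(\overline B_1)$ depend continuously on $(\lambda,\tau,r)\in\mathcal O$. Moreover
$\tilde v\to U$ in $C^1_{loc}(\R^d)$, and
\begin{equation}\tag{3.4}
|v|\le C\Theta\quad\text{in }\R^N,\qquad |\nabla v|\le\frac{C\Theta}{\delta\ell}\quad\text{in }B_1 .
\end{equation}}

\begin{proof}
Let $\mathcal N(\phi)=(V+\phi)_+^p-V^p-pV^{p-1}\phi$. Then (3.3) is equivalent to
$$
(\phi,c)=\mathcal T^{-1}\big(\cK[R+\mathcal N(\phi)],\,0\big).
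$$
Since $0<V\le C\Theta$, for $\|\phi_1\|,\|\phi_2\|\le\rho\le1$ we have
$$
\|\mathcal N(\phi_1)-\mathcal N(\phi_2)\|_*\le C\rho^{\min\{1,q\}}\|\phi_1-\phi_2\| .
$$
By Lemma 2.2 and Propositions 2.3 and 3.1, the map above is a contraction of a ball of small
fixed radius $\rho$. Its fixed point satisfies $\|\phi\|+|c|\le C\|\cK R\|=o(1)$.

For fixed $p$ and $k$, the norm $\|\cdot\|$ is equivalent to the supremum norm. The weight, the
operator $\mathcal T$ and the functions $V,R$ depend continuously on the parameters in that
norm. Hence so does the fixed point, and elliptic estimates give continuity in
$C^1(\overline B_1)$. They also improve the locally uniform convergence $\tilde v\to U$ to
$C^1_{loc}$.

The first bound in (3.4) is clear. For $x\in B_1$, consider the ball with center $x$ and radius
$\delta\ell(x)/10$. It lies in $B_{4/3}$, and on it $\ell$ and $\Theta$ are comparable to their
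values at $x$. There, by Lemma 2.1(iii),
$|\cL v|\le C\delta^{-2}\Theta^{p_d^*}\le C\Theta/(\delta\ell)^2$. The interior gradient estimate
gives the second bound.
\end{proof}

\section{Finite dimensional reduction}

It remains to choose $(\lambda,\tau,r)$ so that $c=0$. Let $v$ be given by Proposition 3.2 and put
$$
\cE=\cL v-\delta^{-2}v_+^p=\delta^{-2}\,c\cdot\cZ .
$$
We introduce three continuous functions on $\mathcal O$:
\begin{align*}
P_0&=\int_{B_{h/4}(\xi_0)}\cE\Big[(x-\xi_0)\cdot\nabla v+\frac{d-2}2v\Big],\\
P_1&=\int_{B_1}a\,\cE\Big[\partial_1v+\frac12(\partial_1\log a)\,v\Big],\\
P_2&=\int_{B_1}a\,\cE\Big[x\cdot\nabla v+\frac12\big(d-2+x\cdot\nabla\log a\big)v\Big].
\end{align*}

\medskip
\noindent{\bf Proposition 4.1.} {\it If $P_0=P_1=P_2=0$, then $c=0$.}

\begin{proof}
The function $\cE$ is supported in the balls $\overline B_{2\delta}(\xi_j)$. By symmetry these
balls contribute equally to $P_1$, and also to $P_2$. Substitute $x=\xi_0+\delta\zeta$, and use
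$\tilde v\to U$ in $C^1_{loc}$ together with $\delta=o(\sqrt\ve)$. This gives
\begin{gather*}
\delta^{2-d}P_0=b_0c_0+o(|c|),\qquad
\frac{\delta^{3-d}}{k\,a(0)}P_1=b_1c_1+o(|c|),\\
\frac{\delta^{3-d}}{k\,a(0)\sqrt\ve}P_2=\tau b_1c_1+rb_2c_2+o(|c|).
\end{gather*}
The leading part is a triangular system with uniformly bounded inverse, because $r\ge1$.
\end{proof}

Define the measure $d\mu=\delta^{-2}a\,v_+^{p+1}\mathbf 1_{B_{1/2}}\,dx$, and let $M$ be its total
mass. Since $\tilde v\to U$ and $v$ is symmetric,
\begin{equation}\tag{4.1}
M\ge k\delta^{d-2}/C .
\end{equation}

\medskip
\noindent{\bf Proposition 4.2.} {\it The following expansions hold:
\begin{align}
P_0&=\ve\,\delta^{d-2}\big[A_1\lambda-A_2+o(1)\big],\tag{4.2}\\
P_1&=\frac{M\sqrt\ve}d\,\big[\kappa\tau+o(1)\big],\tag{4.3}\\
P_2&=\frac{M\ve}d\,\Big[\kappa\tau^2+\frac{r^2}2-d+o(1)\Big].\tag{4.4}
\end{align}}

\begin{proof}
We begin with (4.2). Let $B=B_{h/4}(\xi_0)$ and $\Psi=(x-\xi_0)\cdot\nabla v+\frac{d-2}2v$.
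For a sphere $S$ of radius $\rho$ with outer normal $\nu$, write
$$
\mathcal P(v,S)=\int_S\Big[\rho(\partial_\nu v)^2-\frac\rho2|\nabla v|^2
+\frac{d-2}2\,v\,\partial_\nu v\Big].
$$
Integration by parts gives $\int_B(-\Delta v)\Psi=-\mathcal P(v,\partial B)$. Since
$\frac{d-2}2-\frac d{p+1}=\ve$, we obtain
\begin{equation}\tag{4.5}
P_0=-\mathcal P(v,\partial B)-\frac\ve{\delta^2}\int_Bv_+^{p+1}
-\frac{h}{4(p+1)\delta^2}\int_{\partial B}v_+^{p+1}
+\int_B(\beta v-\nabla\log a\cdot\nabla v)\Psi .
\end{equation}
In $B$ we have $|v|+\delta\ell_0|\nabla v|\le C\ell_0^{2-d}$, by (3.4) and Lemma 2.1(ii). We also
have $|\nabla\log a|+\delta\ell_0\le C\sqrt\ve$ there. By dominated convergence, the second term
on the right of (4.5) equals $-\ve\delta^{d-2}(A_2+o(1))$. The third is
$O(\delta^{d-2}H^{-d})=o(\ve)\delta^{d-2}$. By (2.3), the fourth is at most
$$
C\sqrt\ve\,\delta^{d-1}\int_{|\zeta|\le H}(1+|\zeta|)^{3-2d}\,d\zeta
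\le C\ve\,\delta^{d-2}\,\frac{\log H}H=o(\ve)\,\delta^{d-2}
$$
in absolute value.

For the first term, set $\hat v(\zeta)=H^{d-2}v(\xi_0+h\zeta)$ and
$$
G(\zeta)=\gamma|\zeta|^{2-d}+\gamma\sum_{j=1}^{k-1}\Big|\zeta-\frac{\xi_j-\xi_0}h\Big|^{2-d}.
$$
On the annulus $\frac18\le|\zeta|\le\frac12$ the function $G$ is harmonic and bounded in $C^1$.
There $\Theta\asymp H^{2-d}$, so (2.5) and $\|\phi\|=o(1)$ give $\hat v-G=o(1)$. Moreover $\cE=0$
there, so the equation and (3.4) give $|\Delta\hat v|\le C(h+H^{-2})=o(1)$. Hence
$\hat v-G=o(1)$ in $C^1$ near the sphere $S=\{|\zeta|=\frac14\}$.

As $G$ is harmonic for $0<|\zeta|\le\frac12$, the number $\mathcal P(G,\{|\zeta|=\rho\})$ does not
depend on $\rho\le\frac12$. The regular part of $G$ equals $\gamma\sigma_k$ at the origin, so
letting $\rho\to0$ gives $\mathcal P(G,S)=-A_1\sigma_k$. By scaling and (2.2),
$$
-\mathcal P(v,\partial B)=-\delta^{d-2}H^{2-d}\,\mathcal P(\hat v,S)
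=\ve\,\delta^{d-2}\big(A_1\lambda+o(1)\big).
$$
This proves (4.2).

We turn to (4.3) and (4.4). Let $Y$ be a smooth vector field and $f$ a smooth function, both
compactly supported in $B_1$, and put $D=a^{-1}\dv(aY)$. Integration by parts gives
\begin{equation}\tag{4.6}
\begin{aligned}
\int a\,\cE\,(Y\cdot\nabla v+fv)
&=\int a\Big[\sum_{i,j}\partial_iY_j\,\partial_iv\,\partial_jv
+\Big(f-\frac D2\Big)|\nabla v|^2\Big]\\
&\quad+\delta^{-2}\int a\Big(\frac D{p+1}-f\Big)v_+^{p+1}
+\int\Big[\beta a\Big(f-\frac D2\Big)-\frac12\dv(a\nabla f)\Big]v^2 .
\end{aligned}
\end{equation}
Fix $\eta\in C_c^\infty(B_1)$ with $\eta=1$ in $B_{1/2}$. We use the two choices
$$
(Y,f)=\eta\,\big(e_1,\ \tfrac12\partial_1\log a\big),\qquad
(Y,f)=\eta\,\big(x,\ \tfrac12(d-2+x\cdot\nabla\log a)\big).
$$
The left side of (4.6) is then $P_1$ and $P_2$, respectively. In both cases the first integrand
on the right vanishes in $B_{1/2}$, and the last integral is $O(I)$. In $B_1\setminus B_{1/2}$,
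by (3.4) and Lemma 2.1, $|\nabla v|^2+\delta^{-2}v_+^{p+1}\le C\omega^2\le CI$. Therefore
\begin{equation}\tag{4.7}
P_1=-\vartheta\int\partial_1\log a\,d\mu+O(I),\qquad
P_2=-\int\big(\ve+\vartheta\,x\cdot\nabla\log a\big)\,d\mu+O(I).
\end{equation}

By Lemma 2.1(iv) and (4.1), $I=o(\ve)M$. Let $s(x)=\min_j|x-\xi_j|\le\delta\ell$. By
Lemma 2.1(iii),
$$
\int s^2\,d\mu\le C\int_{B_1}\ell^2\Theta^q\,\Theta^2\le CI=o(\ve)M,
$$
and so $\int s\,d\mu=o(\sqrt\ve)M$ by the Cauchy--Schwarz inequality. Comparing $x$ with the
nearest vertex and using (2.1), we find in $B_{1/2}$
\begin{align*}
\partial_1\log a&=-\kappa\tau\sqrt\ve+O(\ve+s),\\
x\cdot\nabla\log a&=-\ve\Big(\kappa\tau^2+\frac{r^2}2\Big)+O\big(\ve^{3/2}+\sqrt\ve\,s+s^2\big).
\end{align*}
Inserting these in (4.7) and using $\vartheta\to1/d$, we get (4.3) and (4.4).
\end{proof}

\section{Proofs of theorems}

\noindent{\bf Proof of Theorems 1.1 and 1.2.} The two theorems are the cases $m=0$ and $m\ge1$ of
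one argument. By Proposition 4.2, for small $\ve$:
\begin{itemize}
\item $P_0<0$ on the face $\lambda=\lambda_*/2$ of $\mathcal O$, and $P_0>0$ on the face
$\lambda=2\lambda_*$;
\item $P_1<0$ on the face $\tau=-1$, and $P_1>0$ on the face $\tau=1$;
\item $P_2<0$ on the face $r=1$, since $\kappa\tau^2+\frac12\le\frac32<d$, and $P_2>0$ on the face
$r=2d$.
\end{itemize}
By the Poincar\'e--Miranda theorem, $P_0,P_1,P_2$ have a common zero in $\mathcal O$. By
(4.2)--(4.4), it satisfies $(\lambda,\tau,r)=(\lambda_*,0,\sqrt{2d})+o(1)$. At this point $c=0$ by
Proposition 4.1. So $v\not\equiv0$ solves (2.4), and $w_{p,k}=\delta^{-2\beta}v$ is a solution of
(1.1) that vanishes at infinity.

For $|x|\le6d\sqrt\ve$ we have $v=\sum_jU_j+o(1)$ by (2.5). Elsewhere
$\ell\ge3d\sqrt\ve/\delta\to\infty$, so both $v$ and $\sum_jU_j$ are $o(1)$ by Lemma 2.1(ii).
Together with (2.3), this proves (1.4) and the statement about the polygon.

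The rotation by $\pi/k$ in the $(x_2,x_3)$-plane is an orthogonal map of $\R^N$. It sends $\xi_0$,
where $v=1+o(1)$, to a point at distance at least $h/2$ from all vertices, where $v=o(1)$. Hence
$w_{p,k}$ is not radial.

Next, $\max v=1+o(1)$, and $v<\frac14$ on $\{\ell\ge L\}$ for a fixed large $L$. Recall that
$\tilde v\to U$ in $C^1_{loc}$ and that $U$ has negative radial derivative away from the origin.
So in the variable $x$ the set $\{v>\frac12\max v\}$ is a disjoint union of $k$ star-shaped
domains. Its preimage in $\R^N$ also has $k$ components.

It remains to prove (1.5). Write $w=w_{p,k}$, and note that for each $s>0$
$$
\cL|y|^{-s}=\Big(\beta-\frac s2\Big)|y|^{-s}+O(|y|^{-s-2})\qquad\text{as }|y|\to\infty .
$$
Outside a large ball $w^{p-1}\le\beta/4$. There the operator $\cL-w^{p-1}$ annihilates $w$ and
obeys the comparison principle for functions vanishing at infinity. The function $|y|^{-\beta}$
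is a supersolution for large $|y|$, so $w^{p-1}\le C_{p,k}/|y|$. It follows that, for large $|y|$,
$|y|^{-2\beta}(1-|y|^{-1/2})$ is a supersolution and $|y|^{-2\beta}(1+|y|^{-1/2})$ is a
subsolution. Comparison gives (1.5). Finally, (1.5) shows that the function (1.2) is bounded by
$C_{p,k}|y|^{-2\beta}$ for all $t<T$, while $u(0,t)\to\infty$. \hfill$\square$

\medskip
\noindent{\bf Proof of Theorem 1.3.} For $d\ge5$, all estimates in Sections 2--4 are uniform in
$k$. So the preceding proof works for every $k\ge2$ and $0<\ve<\ve_0$, with $\ve_0$ independent of
$k$. We may assume $d\ve_0<1$. The number of components of $\{w>\frac12\max w\}$ is invariant under
orthogonal maps, so different values of $k$ give inequivalent solutions.

Now fix $p$ and let $k\to\infty$. By (1.4), $k\delta$ stays between two positive constants.
Testing (1.1) against $w\,e^{-|y|^2/4}$ gives
$E(w)=\vartheta\int_{\R^N}w^{p+1}e^{-|y|^2/4}dy$. Since $2\beta(p+1)=1/\vartheta$ and
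$d-1/\vartheta=\ve/\vartheta\le d\ve$, estimate (4.1) yields
$$
E(w_{p,k})\ge\frac1C\,k\,\delta^{d-1/\vartheta}\ge\frac1C\,k\,\delta^{d\ve}\to\infty .
$$
At a point $y$ with $x=\xi_0$ we have $|y|\ge\sqrt\ve$ and $w_{p,k}\ge\frac12\delta^{-2\beta}$.
Thus $\sup|y|^{2\beta}w_{p,k}\to\infty$. \hfill$\square$

\section*{Appendix A}

Here we collect the properties of $\cL$ that were used. The constants are uniform for $p$ near
$p_d^*$.

\medskip
\noindent{\bf Lemma A.1.} {\it For $F\in L^\infty(\R^N)$, the equation $\cL u=F$ has a unique
bounded solution $u=\cL^{-1}F$ belonging to $W^{2,s}_{loc}$ for all $s<\infty$. It satisfies
$\|u\|_\infty\le\|F\|_\infty/\beta$, and $u>0$ if $F\ge0$, $F\not\equiv0$. If $F$ is symmetric, or
vanishes at infinity, so does $u$. If $g$ is bounded and vanishes at infinity, then
$\phi\mapsto\cL^{-1}(g\phi)$ is compact in the supremum norm.}

\begin{proof}
Mehler's formula gives the solution
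$$
u(y)=(4\pi)^{-N/2}\int_0^\infty e^{-\beta t}\int_{\R^N}
F\big(e^{-t/2}y+\sqrt{1-e^{-t}}\,\bar y\big)\,e^{-|\bar y|^2/4}\,d\bar y\,dt .
$$
It is unique by the maximum principle, since $|y|^2+C$ is a positive supersolution for large $C$.
The bound, positivity and symmetry are read off from the formula, and decay follows by dominated
convergence. For $\|\phi\|_\infty\le1$, the functions $\cL^{-1}(g\phi)$ are locally bounded in
$C^1$ and are dominated by $\cL^{-1}|g|$, which vanishes at infinity. This gives compactness.
\end{proof}

\noindent{\bf Lemma A.2.} {\it Let $F=F(x)$ be bounded and supported in $\overline B_1$, and let
$\Gamma$ be the fundamental solution of $-\Delta$ in $\R^d$. Then for $x\in\overline B_{4/3}$,
$$
\big|\cL^{-1}F(x)-\Gamma*F(x)\big|\le C\int_{B_1}\big(1+|x-x'|^{5/2-d}\big)|F(x')|\,dx' .
$$
In particular, $|\cL^{-1}F(x)|\le C\int_{B_1}|x-x'|^{2-d}|F(x')|\,dx'$ for such $x$.}

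\begin{proof}
We use Levi's parametrix. Let $\Gamma_0$ be $\Gamma$ multiplied by a cut-off function that equals
$1$ near $0$ and is supported in $B_{1/(10d)}$. Then $\cL(\Gamma_0*F)=F-QF$, where $Q$ is an
integral operator whose kernel is $O(|x-x'|^{1-d})$ and vanishes for $|x-x'|\ge1/(10d)$.
Iterating $d+1$ times keeps all supports inside $B_{4/3}$ and gives
$$
\cL^{-1}F=\Gamma_0*F+\sum_{i=1}^d\Gamma_0*Q^iF+\cL^{-1}Q^{d+1}F .
$$
By the usual rule for composing weakly singular kernels, each term of the sum has kernel
$O(|x-x'|^{5/2-d})$, and $Q^{d+1}$ has a bounded kernel. Since $\Gamma-\Gamma_0$ is bounded, the
claim follows from Lemma A.1.
\end{proof}

\section*{Appendix B}

\noindent{\bf Proof of Lemma 2.1.}
(i) Any two vertices are at distance at least $h$, and a ball of radius $\rho$ contains at most
$1+C\rho/h$ vertices. Order the vertices by their distance from $x$. For $n\ge2$, the $n$-th one
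is then at distance at least $nh/C$, so the sum is at most $CH^{-s}\sum_{n=2}^kn^{-s}$. If
$d\ge5$, then $s\ge3/2$ and the last sum is bounded independently of $k$.

(ii) By (2.3), $\omega\le k\delta=o(1)$, so the first claim follows from (i) with $s=d-2$.
In $\overline B_{4/3}$ we have $\ell_j\le C/\delta$ for all $j$, and hence
$\omega\le C\sum_j\ell_j^{2-d}$. In $B_{h/2}(\xi_0)$ we have $\ell=\ell_0\le H$, and the second
claim follows from (i). Outside $B_{1/2}$ we have $\ell_j\ge1/(4\delta)$, which gives the third.

(iii) The first inequality was just proved. For the second we must show that
$\big(\sum_j\ell_j^{2-d}\big)^q\le C\sum_j\ell_j^{-\alpha}$. If $d\le4$, this holds because $k$ is
fixed and $\alpha\le4$. If $d\ge6$, then $q\le1$ and the left side is at most $\sum_j\ell_j^{-4}$.
If $d=5$, H\"older's inequality and (i) give
$$
\Big(\sum_j\ell_j^{-3}\Big)^{4/3}\le\Big(\sum_j\ell_j^{-7/2}\Big)
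\Big(\sum_j\ell_j^{-3/2}\Big)^{1/3}\le C\sum_j\ell_j^{-7/2}.
$$
Finally, $\ell^2\Theta^q\le C\sum_j\ell_j^{2-\alpha}\le C$ by (i).

(iv) We have $\delta^{-2}\omega^q=\delta^2k^q$. This is $o(1)$ if $k$ is fixed, and it is at most
$(k\delta)^2=o(1)$ if $d\ge5$. By (iii) and the Cauchy--Schwarz inequality,
$I\le Ck^2\int_{B_1}\ell_0^{4-2d}$. Using (2.3), we get
$$
\frac I{k\delta^{d-2}}\le
\begin{cases}
C\delta\le C\ve^{3/2},&d=3,\\
C\delta^2|\log\delta|\le C\ve^2|\log\ve|,&d=4,\\
Ck\delta^2\le C\ve H^{-2},&d\ge5 .
\end{cases}
$$
Each of these is $o(\ve)$. \hfill$\square$

\medskip
\noindent{\bf Proof of Lemma 2.2.} We claim that, uniformly for $L\ge1$,
\begin{equation}\tag{B1}
\cK\big[\Theta^{p_d^*}\mathbf 1_{\{\ell\ge L\}}\big]\le C\big(L^{-1/2}+o(1)\big)\Theta .
\end{equation}
By Lemmas A.1 and 2.1, the part of the source outside $B_1$ contributes at most
$C\delta^{-2}\omega^{p_d^*}=o(1)\,\omega$. Let $F_L$ be the part inside $B_1$. By Lemma 2.1(iii),
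$$
F_L\le C\sum_{i,j}(L+\ell_i)^{-\alpha}\,\ell_j^{2-d}.
$$
We work in the variable $\zeta=x/\delta$. Since $\ell_j(\zeta)\le|\zeta-\zeta'|+\ell_j(\zeta')$, we
have the standard ``3G'' inequality
$$
|\zeta-\zeta'|^{2-d}\,\ell_j(\zeta')^{2-d}
\le C\,\ell_j(\zeta)^{2-d}\Big(|\zeta-\zeta'|^{2-d}+\big|\zeta'-\xi_j/\delta\big|^{2-d}\Big).
$$
Since $2<\alpha<d$, we also have
$$
\int_{\R^d}|\zeta-\zeta'|^{2-d}\big(L+\ell_i(\zeta')\big)^{-\alpha}d\zeta'
\le C\big(L+\ell_i(\zeta)\big)^{2-\alpha}.
$$
Return to the variable $x$. By Lemma A.2 and Lemma 2.1(i), for $x\in\overline B_{4/3}$,
\begin{align*}
\cK F_L(x)&\le C\sum_j\ell_j(x)^{2-d}\sum_i
\Big[\big(L+\ell_i(x)\big)^{2-\alpha}+\big(L+\ell_i(\xi_j)\big)^{2-\alpha}\Big]\\
&\le C\big(L^{2-\alpha}+H^{2-\alpha}\big)\Theta(x).
\end{align*}
On $\partial B_{4/3}$ we have $\Theta\le C\omega$, and $\Theta\ge\omega$ everywhere. So the maximum
principle extends this bound to the complement of $B_{4/3}$. As $\alpha\ge5/2$, (B1) follows.

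Taking $L=1$ gives $\|\cK F\|\le C\|F\|_*$. On $\{\ell\le L\}$ we have
$\Theta^{p_d^*}\ge L^{-d-2}$. Splitting $F$ along $\{\ell=L\}$ and using its symmetry, we obtain
$$
\|\cK F\|\le CL^{d+2}\sup_{|\zeta|\le L}|\tilde F|+C\big(L^{-1/2}+o(1)\big)\|F\|_* .
$$
Letting $\ve\to0$ and then $L\to\infty$ proves the second assertion. \hfill$\square$

\begin{thebibliography}{DLMWZ}

\bibitem[ACP]{ACP} N. Ackermann, M. Clapp, A. Pistoia, Boundary clustered layers near the higher
critical exponents, J. Differential Equations 254 (2013).

\bibitem[BE]{BE} G. Bianchi, H. Egnell, A note on the Sobolev inequality, J. Funct. Anal. 100 (1991).

\bibitem[BQ]{BQ} C. Budd, Y.-W. Qi, The existence of bounded solutions of a semilinear elliptic
equation, J. Differential Equations 82 (1989).

\bibitem[CRS]{CRS} C. Collot, P. Rapha\"el, J. Szeftel, On the stability of type I blow up for the
energy super critical heat equation, Mem. Amer. Math. Soc. 260 (2019).

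\bibitem[DFM]{DFM} M. del Pino, P. Felmer, M. Musso, Two-bubble solutions in the super-critical
Bahri--Coron's problem, Calc. Var. Partial Differential Equations 16 (2003).

\bibitem[DLMWZ]{DLMWZ} M. del Pino, C.-C. Lai, M. Musso, J. Wei, Y. Zhou, New type II finite time
blow-up for the energy supercritical heat equation, arXiv preprint, 2020.

\bibitem[GK]{GK} Y. Giga, R. V. Kohn, Asymptotically self-similar blow-up of semilinear heat
equations, Comm. Pure Appl. Math. 38 (1985).

\bibitem[L1]{L1} L. A. Lepin, Countable spectrum of eigenfunctions of a nonlinear heat-conduction
equation with distributed parameters, Differentsial'nye Uravneniya 24 (1988).

\bibitem[L2]{L2} L. A. Lepin, Self-similar solutions of a semilinear heat equation,
Mat. Model. 2 (1990).

\bibitem[MRS]{MRS} F. Merle, P. Rapha\"el, J. Szeftel, On strongly anisotropic type I blowup,
Int. Math. Res. Not. (2020).

\bibitem[M1]{M1} N. Mizoguchi, Blowup behavior of solutions for a semilinear heat equation with
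supercritical nonlinearity, J. Differential Equations 205 (2004).

\bibitem[M2]{M2} N. Mizoguchi, Nonexistence of backward self-similar blowup solutions to a
supercritical semilinear heat equation, J. Funct. Anal. 257 (2009).

\bibitem[PWY]{PWY} S. Peng, C. Wang, S. Yan, Construction of solutions via local Pohozaev
identities, J. Funct. Anal. 274 (2018).

\bibitem[PV]{PV} A. Pistoia, G. Vaira, Clustering phenomena for linear perturbation of the Yamabe
equation, in: Partial Differential Equations Arising from Physics and Geometry, Cambridge
University Press, 2019.

\bibitem[PQ]{PQ} P. Pol\'a\v cik, P. Quittner, On the multiplicity of self-similar solutions of the
semilinear heat equation, Nonlinear Anal. 191 (2020).

\bibitem[QS]{QS} P. Quittner, Ph. Souplet, Superlinear Parabolic Problems, 2nd ed.,
Birkh\"auser, 2019.

\bibitem[R]{R} O. Rey, The role of the Green's function in a nonlinear elliptic equation involving
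the critical Sobolev exponent, J. Funct. Anal. 89 (1990).

\bibitem[T]{T} W. C. Troy, The existence of bounded solutions of a semilinear heat equation,
SIAM J. Math. Anal. 18 (1987).

\bibitem[WWW]{WWW} K. Wang, J. Wei, K. Wu, F-stability, entropy and energy gap for supercritical
Fujita equation, arXiv preprint, 2024.

\bibitem[WY]{WY} J. Wei, S. Yan, Infinitely many solutions for the prescribed scalar curvature
problem on $\mathbb S^N$, J. Funct. Anal. 258 (2010).

\bibitem[WYZ]{WYZ} J. Wei, D. Ye, F. Zhou, Bubbling solutions for an anisotropic Emden--Fowler
equation, Calc. Var. Partial Differential Equations 28 (2007).

\bibitem[Z]{Z} Y. Zhang, Concentrating solutions for an anisotropic planar elliptic Neumann problem
with Hardy--H\'enon weight and large exponent, arXiv preprint, March 2020.

\end{thebibliography}

\end{document}
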